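\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\def\cJ{{\mathcal J}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\renewcommand{\d}{\mathrm{d}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Asm}[Thm]{Assumption}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}
\title{Existence and Non-Existence of Markov Perfect Equilibria\\ in Finite-State Mean-Field Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
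\maketitle

\begin{abstract}
\noindent
We determine which interactions guarantee that a finite-state mean-field game has a Markov perfect equilibrium, that is, a global and possibly discontinuous solution of its Nash-Lasry-Lions (master) equation. For real-analytic couplings, a solution exists for every strongly convex switching cost if and only if the coupling is Lasry-Lions monotone or derives from a potential. For any other such coupling, we construct a smooth cost for which there is no solution of any regularity, not even almost everywhere. The failure occurs in continuous time and for all small time steps, and it survives small perturbations of the coupling. It also occurs in a rock-paper-scissors game with the standard quadratic cost. In these games, no selection among the mean-field equilibria is time-consistent, and the finite-player equilibria cannot converge in the way they do in the known examples with shocks.
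\end{abstract}

\section{Introduction}

Mean-field games (MFGs), which go back to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}, describe competition within a continuum of small players. An equilibrium of such a game is attached to one initial distribution, and it exists under very mild assumptions. A \emph{Markov perfect equilibrium (MPE)} is more demanding. It is a single feedback rule, depending on time and on the current distribution, that is an equilibrium from every initial condition. Its value solves the master equation \cite{CDLL}, also called the Nash-Lasry-Lions (NLL) equation.

With finitely many players and states, an MPE exists on every horizon. It is unique in continuous time by Gomes, Mohr and Souza \cite{GMS}, and for small time steps by H\"ofer, Soner and Y\i lmaz \cite{HSY}. For a general mean-field game, however, \cite{HSY} obtains an MPE only on short horizons. On long horizons, two structures are known to work whatever the convex cost of control. If the interaction is \emph{monotone}, equilibria are unique. If it derives from a \emph{potential}, there may be many equilibria and the value may have shocks, but a variational problem selects among the equilibria in a consistent way \cite{CD1,CD2}. One would like a theory of discontinuous solutions for all remaining games, obtained from the finite-player limit, from a vanishing noise or from an entropy condition. Any such theory that selects equilibria consistently in time presupposes that a mean-field MPE exists.

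We show that it need not exist, and that among analytic interactions the two known structures are the only ones that guarantee it. The obstruction is elementary. Call an equilibrium \emph{forced} if it is the only one starting from its initial condition. If two forced equilibria reach the same distribution at the same time with different velocities, then no feedback rule can generate both. The work lies in producing such a pair from an arbitrary interaction that is neither monotone nor potential. Such an interaction has a direction $\xi$ in which coordination creates multiple equilibria, and a second direction $\eta$ in which its antisymmetric part counteracts this coordination. We design a cost under which the population can move along $\xi$ and, slightly earlier, along $\eta$. Seen backward from the horizon, multiplicity first appears and then disappears, and the equilibria that have crossed become forced.

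There are three main results. Theorem \ref{thm:dichotomy} is the characterization just described, and it rests on a local criterion for $C^1$ data, Theorem \ref{thm:local}. Theorem \ref{thm:RPS} shows that the phenomenon does not depend on an artificial cost: it occurs with three states, a linear interaction and the quadratic cost. Corollary \ref{cor:N} draws the consequence for the finite-player limit.

\vspace{1em}
\textbf{Notation.} The state space is $\cX=\{1,\ldots,d\}$, and $e_x$ are the unit vectors of $\R^d$. We write $\Sigma$ for the probability simplex, $\Sigma^\circ$ for its relative interior, $E:=\{\xi\in\R^d:\sum_x\xi_x=0\}$ for its tangent space and $\Pi$ for the orthogonal projection onto $E$. The Euclidean norm is $|\cdot|$, and $\Delta_xu:=(u_z-u_x)_{z\neq x}$ for $u\in\R^d$. Distributions multiply rate matrices from the left. A linear map $C:E\to E$ is \emph{monotone} if $\xi\cdot C\xi\geq0$ for all $\xi\in E$.

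\section{Problems and main results}

\subsection{The mean-field problem}

We treat discrete and continuous time together. Fix a time step $h\geq0$ and a horizon $T>0$. If $h>0$, then $T\in h\N$ and $\bar\cT:=\{0,h,\ldots,T\}$. In this case, $D_h\phi_s:=(\phi_{s+h}-\phi_s)/h$, and $\int_t^T\phi_s\,\d s$ stands for $h\sum_{t\leq s<T}\phi_s$. If $h=0$, then $\bar\cT:=[0,T]$ and $D_0$ is the time derivative. In both cases, $\cT:=\bar\cT\setminus\{T\}$.

Given a thermal noise level $\sigma^2\geq0$, a player in state $x$ chooses transition rates $a=(a_z)_{z\neq x}$ from the set
$$
\cR:=\Bigl\{a\in[\sigma^2,\infty)^{d-1}: h\sum_{z\neq x}a_z\leq1\Bigr\},
$$
which we assume to be non-empty. For $h>0$, the probability of moving to $z$ is $ha_z$. If the population has distribution $\mu_s$, the player pays $\ell(x,a)+F_x(\mu_s)$ per unit of time, and $g_x(\mu_T)$ at the end. We call $\ell$ the \emph{switching cost} and $(F,g)$ the \emph{coupling}. The following conditions are always in force.

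\begin{Asm}
The maps $F,g:\Sigma\to\R^d$ are of class $C^1$. The functions $\ell(x,\cdot):[0,\infty)^{d-1}\to\R$ are continuous, and $\ell(x,a)-\gamma|a|^2$ is convex in $a$ for some $\gamma>0$.
\end{Asm}

This is the model of \cite{HSY} with separable costs. Adding constants makes all costs non-negative, as required there, and does not affect the equilibria.

\begin{Def}
The coupling is \emph{monotone} if both $F$ and $g$ satisfy the Lasry-Lions inequality
$$
(\mu-\nu)\cdot(F(\mu)-F(\nu))\geq0,\qquad(\mu-\nu)\cdot(g(\mu)-g(\nu))\geq0,\qquad\mu,\nu\in\Sigma.
$$
It is \emph{potential} if there are $\mathcal F,\mathcal G\in C^1(\Sigma)$ with $D\mathcal F(\mu)\xi=\xi\cdot F(\mu)$ and $D\mathcal G(\mu)\xi=\xi\cdot g(\mu)$ for all $\xi\in E$.
\end{Def}

The Hamiltonian is
$$
H_x(u):=\min_{a\in\cR}\,\{\ell(x,a)+a\cdot\Delta_xu\},\qquad u\in\R^d.
$$
Its minimizer $\hat a(x,u)$ is unique and Lipschitz in $u$, and
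\begin{equation}\label{eq:convex}
\ell(x,a)+a\cdot\Delta_xu\geq H_x(u)+\gamma|a-\hat a(x,u)|^2,\qquad a\in\cR.
\end{equation}
Let $Q(u)$ be the rate matrix with off-diagonal entries $\hat a_z(x,u)$ and zero row sums. Its $x$th row is $\nabla H_x(u)$. An \emph{equilibrium} starting from $(t,\mu)\in\cT\times\Sigma$ is a solution $(\mu_s,u_s)_{t\leq s\leq T}$ of
\begin{equation}\tag{MFG system}\label{eq:MFG}
-D_hu_s=H(u_{s+h})+F(\mu_s),\qquad D_h\mu_s=\mu_sQ(u_{s+h}),\qquad\mu_t=\mu,\quad u_T=g(\mu_T).
\end{equation}
The flow $(\mu_s)$ determines $(u_s)$. Equilibria exist for every initial condition, by the fixed-point theorems of Brouwer and Schauder; see \cite{HSY,GMS}.

For $h>0$, the mean-field NLL equation for a value function $V(t,\mu)\in\R^d$ and a rate matrix $\bar\alpha(t,\mu)$ is
\begin{equation}\tag{MF-NLL}\label{eq:NLL}
\left\{
\begin{aligned}
V(t,\mu)&=V(t+h,\mu')+h\bigl[H(V(t+h,\mu'))+F(\mu)\bigr],\\
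\bar\alpha(t,\mu)&=Q(V(t+h,\mu')),\qquad\mu'=\mu+h\mu\bar\alpha(t,\mu),\\
V(T,\mu)&=g(\mu).
\end{aligned}
\right.
\end{equation}
For $h=0$, it becomes the master equation $-\partial_tV=H(V)+F(\mu)+D_\mu V\,[\mu Q(V)]$. Since $V$ may be discontinuous, we read this equation along its characteristics.

\begin{Def}\label{def:solution}
\phantom{.}
\begin{enumerate}[(i)]
\item A pair $(V,\bar\alpha)$ with $V(T,\cdot)=g$ is a \emph{solution} of \eqref{eq:NLL}, and $\bar\alpha$ is an \emph{MPE}, if from every $(t,\mu)\in\cT\times\Sigma$ there is an equilibrium with
$$
u_s=V(s,\mu_s)\quad\text{and}\quad Q(u_{s+h})=\bar\alpha(s,\mu_s)\qquad\text{for all }s\in\cT,\ s\geq t.
$$
\item A Lebesgue measurable $\bar\alpha$ is an \emph{almost-everywhere MPE} if from almost every $(t,\mu)$ there is an equilibrium with $Q(u_{s+h})=\bar\alpha(s,\mu_s)$ for almost every $s\geq t$. For $h>0$, time carries the counting measure.
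\end{enumerate}
\end{Def}

For $h>0$, (i) says exactly that \eqref{eq:NLL} holds at every point. For $h=0$, it includes the classical solutions. It requires neither measurability nor uniqueness of the flow generated by $\bar\alpha$.

\subsection{Existence and non-existence}

\begin{Def}\label{def:robust}
The game $(\ell,F,g)$ is \emph{robustly unsolvable} if there are $T_*,\delta>0$ with the following property. Whenever
$$
T\geq T_*,\qquad h,\sigma\in[0,\delta],\qquad\|\tilde F-F\|_{C^1}+\|\tilde g-g\|_{C^1}\leq\delta,
$$
the game $(\ell,\tilde F,\tilde g)$ has neither a solution of \eqref{eq:NLL} nor an almost-everywhere MPE.
\end{Def}

\begin{Thm}[Dichotomy]\label{thm:dichotomy}
Let $F$ and $g$ be real-analytic in $\Sigma^\circ$.
\begin{enumerate}[(i)]
\item If the coupling is monotone or potential, then \eqref{eq:NLL} has a solution for every switching cost and all $h,\sigma,T$.
\item Otherwise, there is a $C^\infty$ switching cost $\ell$ for which $(\ell,F,g)$ is robustly unsolvable.
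\end{enumerate}
\end{Thm}

Part (i) does not use analyticity. Part (ii) follows from a criterion involving the derivatives of the coupling at a single point. For $y\in\Sigma^\circ$, define the linear maps
$$
A_y:=\Pi\,Dg(y)|_E,\qquad B_y:=\Pi\,DF(y)|_E.
$$

\begin{Thm}[Local criterion]\label{thm:local}
Suppose that, at some $y^*\in\Sigma^\circ$, the maps $A_{y^*}$ and $B_{y^*}$ are not both symmetric and not both monotone. Then $(\ell,F,g)$ is robustly unsolvable for some switching cost $\ell$ that is $C^\infty$ and has bounded second derivatives.
\end{Thm}

Every coupling with $d=2$ is potential, so at least three states are needed for non-existence. Three suffice, even for the cost that is standard in the finite-state literature.

\begin{Thm}[Rock-paper-scissors]\label{thm:RPS}
Let $d=3$, $\rho\geq30$, and
$$
\ell(x,a)=\frac12\sum_{z\neq x}a_z^2,\qquad F=0,\qquad g(\mu)=A\mu,\qquad
A=\begin{pmatrix}0&1&-\rho\\-1&0&\rho\\1&-1&0\end{pmatrix}.
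$$
Then $(\ell,F,g)$ is robustly unsolvable.
\end{Thm}

This is rock-paper-scissors in which the stakes against an opponent who plays scissors are multiplied by $\rho$. The static game has a unique symmetric Nash equilibrium for every $\rho>0$. For $\rho=1$, the coupling is monotone and an MPE exists.

\subsection{The finite-player limit}

A symmetric Markov strategy for $N+1$ players can be written as a rate matrix $\alpha^{(N)}(t,z)$, where $z$ is the empirical distribution of all players. Let $Z^{(N)}$ denote the resulting empirical flow. In the two-state examples of \cite{CDFP,BZ}, the finite-player MPE converge away from a shock, and their flows select mean-field equilibria. The next result shows that this picture is impossible in our games.

\begin{Cor}\label{cor:N}
In Theorems \ref{thm:dichotomy} (ii), \ref{thm:local} and \ref{thm:RPS}, the constants $T_*,\delta$ can be chosen so that the following holds for every game as in Definition \ref{def:robust}. No sequence $\alpha^{(N)}$ with $N\to\infty$, and in particular no subsequence of the finite-player MPE, has both of these properties:
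\begin{enumerate}[(a)]
\item $\alpha^{(N)}$ converges locally uniformly to a continuous limit on a dense open subset of $\cT\times\Sigma$.
\item For every $(t,\mu)$, there are initial conditions $Z^{(N)}_t\to\mu$ for which the uniform distance from $Z^{(N)}$ to the set of equilibrium flows starting from $(t,\mu)$ tends to zero in probability.
\end{enumerate}
\end{Cor}

\subsection{Comparison with existing works}

For general data, solutions are known on short horizons \cite{GMS,HSY} and, in continuous time, for as long as they stay Lipschitz \cite{BLL}. Global solutions under monotonicity are constructed in \cite{CDLL,Bertucci,DNTW,Perrin}. Cecchin and Delarue \cite{CD1,CD2} obtain discontinuous solutions for potential games, and Daudin, Jackson and Seeger \cite{DJS} show that open-loop finite-player equilibria select the minimizers in submodular potential games, for generic initial conditions. Part (i) of Theorem \ref{thm:dichotomy} is thus essentially known. Its proof combines the uniqueness argument of \cite{LL} with Krylov's selection procedure \cite[Chapter 12]{SV}. Other sufficient conditions, such as displacement monotonicity \cite{GMMZ} and order preservation \cite{MZ,LS}, restrict the Hamiltonian or the dynamics as well as the coupling, so they do not conflict with part (ii).

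The closest negative result that we know is due to Graber and M\'esz\'aros \cite{GM}. They reduce certain master equations to scalar conservation laws and show that the entropy solution may fail to select an equilibrium. This excludes one selection rule, while our results exclude all time-consistent rules. Existence of MPE under continuity alone is asserted in \cite[Theorem 5]{Vasal} for a related discrete-time model. Theorem \ref{thm:RPS} shows that the analogous statement is false in the present one.

The idea that a state can be reached by two histories that need different continuations is familiar in economics. It underlies the non-existence of recursive equilibria in the examples of Kubler and Schmedders \cite{KS}; see also Santos \cite{Santos}, and \cite{HRR,Levy} for non-existence in stochastic games with a continuum of states. Our contribution is to show that this obstruction arises robustly for every analytic coupling outside the two classical classes.

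Our equilibria have deterministic flows, as in \cite{HSY}. We make no claim about equilibria with public randomization, which may arise as finite-player limits \cite{Lacker}, and we do not decide which of (a) and (b) fails for the finite-player MPE.

\vspace{1em}
\textbf{Structure.} Section \ref{sec:existence} proves Theorem \ref{thm:dichotomy} (i). Section \ref{sec:crossing} shows that a forced crossing implies robust unsolvability and the conclusion of Corollary \ref{cor:N}. Forced crossings are constructed in Section \ref{sec:general} for Theorems \ref{thm:local} and \ref{thm:dichotomy} (ii), and in Section \ref{sec:RPS} for Theorem \ref{thm:RPS}.

\section{Monotone and potential couplings}\label{sec:existence}

A \emph{controlled flow} from $(t,\mu)$ is a pair $(\nu,\beta)$ with $\nu_s\in\Sigma$, $\nu_t=\mu$ and $D_h\nu_s=\nu_s\beta_s$, whose action
$$
I(\nu,\beta):=\int_t^T\sum_{x\in\cX}\nu_s(x)\,\ell(x,\beta_s(x))\,\d s
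$$
is finite. Here $\beta_s$ is a rate matrix, measurable in $s$, whose $x$th row has off-diagonal part $\beta_s(x)\in\cR$.

\begin{Lem}[Verification]\label{lem:verification}
Let $u$ solve $-D_hu_s=H(u_{s+h})+\phi_s$ for a continuous $\phi$. Every controlled flow from $(t,\mu)$ satisfies
$$
I(\nu,\beta)+\int_t^T\nu_s\cdot\phi_s\,\d s+\nu_T\cdot u_T\geq\mu\cdot u_t+\gamma\int_t^T\sum_{x\in\cX}\nu_s(x)\,|\beta_s(x)-\hat a(x,u_{s+h})|^2\,\d s,
$$
with equality if $\beta_s=Q(u_{s+h})$.
\end{Lem}

\begin{proof}
Integrate the identity $D_h(\nu_s\cdot u_s)=\sum_x\nu_s(x)\bigl[\beta_s(x)\cdot\Delta_xu_{s+h}-H_x(u_{s+h})-\phi_s(x)\bigr]$ and use \eqref{eq:convex}.
\end{proof}

The comparison principle for the backward equation also gives
\begin{equation}\label{eq:u-bound}
|u_s|_\infty\leq|u_T|_\infty+(T-s)\Bigl(|H(0)|_\infty+\sup_r|\phi_r|_\infty\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy} (i)]
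We construct non-empty sets $\cM(t,\mu)$ of equilibrium flows from $(t,\mu)$, compact in the uniform topology, with the following property:
\begin{quote}
(P) If $\nu\in\cM(t,\mu)$ and $s>t$, then the restriction of $\nu$ to $[s,T]$ lies in $\cM(s,\nu_s)$. Replacing this restriction by any element of $\cM(s,\nu_s)$ gives an element of $\cM(t,\mu)$.
\end{quote}

\emph{Step 1.} Let the coupling be monotone, and let $(\mu_s,u_s)$ and $(\mu'_s,u'_s)$ be equilibria with the same initial condition. Apply Lemma \ref{lem:verification} to $u$ and both flows, and then to $u'$ and both flows. Adding the results and using monotonicity,
$$
\int_t^T\sum_x(\mu_s(x)+\mu'_s(x))\,|\hat a(x,u_{s+h})-\hat a(x,u'_{s+h})|^2\,\d s\leq0.
$$
Thus both flows solve the same linear forward equation, and they coincide. Let $\cM(t,\mu)$ consist of this unique flow. Property (P) holds because restrictions of equilibria are equilibria.

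\emph{Step 2.} Let the coupling be potential. Consider the functional
$$
\cJ(\nu,\beta):=I(\nu,\beta)+\int_t^T\mathcal F(\nu_s)\,\d s+\mathcal G(\nu_T)
$$
on controlled flows from $(t,\mu)$. In the variables $\nu$ and $j_s(x):=\nu_s(x)\beta_s(x)$, the constraints are closed and convex, and $I$ is convex and lower semicontinuous. Moreover, $I\geq\frac\gamma2\|j\|_{L^2}^2-M$ for a constant $M$. By the direct method, minimizers exist and their $\nu$-components form a compact set $\cM(t,\mu)$. Property (P) holds because $\cJ$ is additive in time.

Let $(\nu,\beta)$ be a minimizer. Perturbing it toward any $(\nu',\beta')$, linearly in the variables $(\nu,j)$, shows that it also minimizes
$$
(\nu',\beta')\mapsto I(\nu',\beta')+\int_t^T\nu'_s\cdot F(\nu_s)\,\d s+\nu'_T\cdot g(\nu_T).
$$
By Lemma \ref{lem:verification} with $\phi_s=F(\nu_s)$ and $u_T=g(\nu_T)$, we get $\nu_s\beta_s=\nu_sQ(u_{s+h})$ for almost every $s$. Hence $\nu$ is an equilibrium flow.

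\emph{Step 3.} Let $(s_k,x_k)$ enumerate a countable dense subset of $\bar\cT\times\cX$. On $\cM(t,\mu)$, minimize the functions $\nu\mapsto\nu_{s_k}(x_k)$ one after the other, skipping those with $s_k<t$. By compactness, exactly one flow $\nu=\nu^{t,\mu}$ survives, the lexicographic minimum. Its restriction to $[s,T]$ is $\nu^{s,\nu_s}$. Otherwise, replacing the restriction by $\nu^{s,\nu_s}$ would give a lexicographically smaller element of $\cM(t,\mu)$, by (P). If $u$ is the value associated with $\nu^{t,\mu}$, then $V(t,\mu):=u_t$ and $\bar\alpha(t,\mu):=Q(u_{t+h})$ define a solution.
\end{proof}

\section{Forced crossings}\label{sec:crossing}

\subsection{A stable configuration}

All maps in this subsection are continuous and act between subsets of affine spaces parallel to $E$.

\begin{Def}
Let $P$ and $R$ be defined on a set $\Omega$. Two distinct interior points $y^0,y^1$ of $\Omega$ form a \emph{forced crossing} of $(P,R)$ if, for $i=0,1$, both maps are $C^1$ near $y^i$ with invertible derivatives at $y^i$, and
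$$
P^{-1}(P(y^i))=\{y^i\},\qquad R(y^0)=R(y^1).
$$
\end{Def}

In the applications, $y$ is the terminal distribution of an equilibrium, $P(y)$ is its initial distribution and $R(y)$ is its distribution at an intermediate time.

\begin{Lem}[Stability]\label{lem:stability}
Let $(y^0,y^1)$ be a forced crossing of $(P,R)$, and let $(P_n,R_n)$ be defined on $\Omega_n$. Suppose that there are a compact set $K\subset\Omega$ with $y^0,y^1$ in its interior and a neighborhood $\cN$ of $\{P(y^0),P(y^1)\}$ such that
\begin{enumerate}[(i)]
\item $P_n^{-1}(\cN)\subset K\subset\Omega_n$ for large $n$;
\item $P_n\to P$ uniformly on $K$, and $(P_n,R_n)\to(P,R)$ in $C^1$ near $y^0$ and $y^1$.
\end{enumerate}
Then there are neighborhoods $O_i$ of $y^i$ such that $P_n^{-1}(P_n(y))=\{y\}$ for all $y\in O_0\cup O_1$ and large $n$. Moreover, for large $n$, the pair $(P_n,R_n)$ has a forced crossing $(y_n^0,y_n^1)$, and $y_n^i\to y^i$.
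\end{Lem}

\begin{proof}
By the inverse function theorem with uniform constants, there are open balls $O'_i\subset K$ around $y^i$ on which, for large $n$, the maps $P_n$ and $R_n$ are diffeomorphisms with uniformly Lipschitz inverses, and $R_n(O'_i)$ contains a ball of fixed radius around $R_n(y^i)$. The compact set $P(K\setminus O'_i)$ does not contain $P(y^i)$. Hence there is a neighborhood $O_i\subset O'_i$ of $y^i$ such that, for large $n$, the set $P_n(O_i)$ lies in $\cN$ and is disjoint from $P_n(K\setminus O'_i)$. With (i), this proves the first claim. For the second, take $y_n^0:=y^0$ and let $y_n^1\in O'_1$ solve $R_n(y_n^1)=R_n(y^0)$.
\end{proof}

\subsection{The obstruction}

Extend $F$ to the affine hull of $\Sigma$ by composing it with the nearest-point projection onto $\Sigma$. For $y\in\Sigma$, solve both equations of \eqref{eq:MFG} backward from $\mu_T=y$ and $u_T=g(y)$. We write $(X_\tau(y),U_\tau(y))$ for the solution at time $T-\tau$ and call it a \emph{characteristic}. For $h=0$,
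\begin{equation}\label{eq:char}
X'=-XQ(U),\qquad U'=H(U)+F(X),
\end{equation}
where primes denote derivatives in $\tau$. For $h>0$,
\begin{equation}\label{eq:char-h}
X_{\tau+h}=X_\tau(\mathrm{Id}+hQ(U_\tau))^{-1},\qquad U_{\tau+h}=U_\tau+h\bigl[H(U_\tau)+F(X_{\tau+h})\bigr].
\end{equation}
By \eqref{eq:u-bound}, characteristics are well defined on any bounded range of $\tau$ if $h$ is small. They do not depend on $T$.

The forward equation preserves $\Sigma$ and, for small $h$, also $\Sigma^\circ$. Therefore, \emph{the equilibria starting from $(T-\tau,\mu)$ correspond bijectively to the points $y\in\Sigma$ with $X_\tau(y)=\mu$.} The \emph{velocity} of a characteristic is $X_\tau Q(U_{\tau-h})$.

\begin{Prop}\label{prop:obstruction}
Let $h=\sigma=0$ and $0<\tau_1<\tau_2$. Suppose that $(X_{\tau_2},X_{\tau_1})$, as a pair of maps on $\Sigma$, has a forced crossing $(y^0,y^1)$ with $X_{\tau_2}(y^i)\in\Sigma^\circ$. Suppose also that the curves $U_\tau(y^i)$, $0\leq\tau\leq\tau_2$, lie in an open set $G\subset\R^d$ with the following properties:
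\begin{enumerate}[(a)]
\item For small $\sigma\geq0$, the matrix $Q^\sigma$ associated with the noise level $\sigma^2$ is $C^1$ on $G$, and $Q^\sigma\to Q$ in $C^1_{\rm loc}(G)$ as $\sigma\to0$.
\item If $u,u'\in G$ and $Q(u)=Q(u')$, then $\Pi u=\Pi u'$.
\end{enumerate}
Then $(\ell,F,g)$ is robustly unsolvable with $T_*=\tau_2$, and the conclusion of Corollary \ref{cor:N} holds.
\end{Prop}

\begin{proof}
\emph{Step 1.} We show that the two velocities at $\tau_1$ differ. Put $\nu:=X_{\tau_1}(y^i)\in\Sigma^\circ$ and $u^i:=U_{\tau_1}(y^i)$. Since $H$ and $Q$ depend only on $\Pi u$, the pair $(X,\Pi U)$ solves a closed equation with a locally Lipschitz right-hand side. As $y^0\neq y^1$, we must have $\Pi u^0\neq\Pi u^1$, so $Q(u^0)\neq Q(u^1)$ by (b). Using \eqref{eq:convex} twice,
$$
\bigl(\nu Q(u^1)-\nu Q(u^0)\bigr)\cdot(u^0-u^1)\geq2\gamma\sum_x\nu_x\,|\hat a(x,u^0)-\hat a(x,u^1)|^2>0.
$$

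\emph{Step 2.} Take any sequence of games with $h_n,\sigma_n\to0$ and $(F_n,g_n)\to(F,g)$ in $C^1$. Let $\tau_j^n$ be the largest multiple of $h_n$ not exceeding $\tau_j$, with $\tau_j^n:=\tau_j$ if $h_n=0$. By \eqref{eq:u-bound}, the values stay in a fixed bounded set, on which the constraint $h_n\sum_za_z\leq1$ is inactive for large $n$. On this set, $(H_n,Q_n)$ is uniformly Lipschitz and converges uniformly to $(H,Q)$. By (a), the convergence holds in $C^1$ near the two curves $U_\tau(y^i)$. The curves $X_\tau(y^i)$ lie in $\Sigma^\circ$, where $F_n\to F$ in $C^1$.

The scheme \eqref{eq:char-h} is a consistent one-step discretization of \eqref{eq:char}. Gronwall's inequality, applied to the equations and to their linearizations, shows that the characteristics converge uniformly on $\Sigma$, and in $C^1$ near $y^0$ and $y^1$. By Lemma \ref{lem:stability} with $K=\Sigma$, the $n$th game has a forced crossing at the times $\tau_1^n<\tau_2^n$ for large $n$. Its initial distributions lie in $\Sigma^\circ$, and its two velocities differ by Step 1. Since the sequence was arbitrary, there is a $\delta>0$ such that every game as in Definition \ref{def:robust} has a crossing of this kind. We fix one such game and drop the index $n$.

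\emph{Step 3.} By Lemma \ref{lem:stability} applied to a constant sequence, there are neighborhoods $O_i$ of $y^i$ such that every $y\in O_i$ gives the only equilibrium starting from $(T-\tau_2,X_{\tau_2}(y))$. Near $(\tau_1,y^i)$, the map
\begin{equation}\label{eq:chart}
(\tau,y)\mapsto(T-\tau,X_\tau(y))
\end{equation}
is a $C^1$ diffeomorphism; for $h>0$, we keep $\tau=\tau_1$ fixed. Hence there is an open neighborhood $W\subset\cT\times\Sigma$ of the crossing point, each point of which lies on a characteristic from $O_0$ and on one from $O_1$. Their velocities define continuous vector fields $b^0,b^1$ on $W$. After shrinking $W$, we have $b^0\neq b^1$ everywhere.

An MPE $\bar\alpha$ must generate all these characteristics. It therefore satisfies $b^0(s,\mu)=\mu\bar\alpha(s,\mu)=b^1(s,\mu)$ on $W$, a contradiction.

Now let $\bar\alpha$ be an almost-everywhere MPE. If $h>0$, its defining property holds at time $T-\tau_2$ for almost every $\mu$. If $h=0$, we achieve this by decreasing $\tau_2$ slightly, which Lemma \ref{lem:stability} permits. As $X_{\tau_2}$ is a diffeomorphism near $y^i$, for almost every $y$ near $y^i$ the characteristic from $y$ follows $\bar\alpha$ at almost all times. By Fubini's theorem in the coordinates \eqref{eq:chart}, $b^0=\mu\bar\alpha=b^1$ almost everywhere near the crossing point. This is again a contradiction.

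\emph{Step 4.} Suppose that $\alpha^{(N)}$ has both properties in Corollary \ref{cor:N}, with limit $\alpha$ on a dense open set $\cO$. Pick $(s,\mu)\in W\cap\cO$. By the second property, each of the two forced flows through $(s,\mu)$ is a limit in probability of empirical flows. When stopped upon leaving a compact neighborhood of $(s,\mu)$ in $\cO$, the process
$$
r\mapsto Z^{(N)}_r-Z^{(N)}_s-\int_s^rZ^{(N)}_{r'}\,\alpha^{(N)}(r',Z^{(N)}_{r'})\,\d r'
$$
is a martingale with variance $O(1/N)$. Letting $N\to\infty$ shows that both flows have velocity $\mu\alpha(s,\mu)$ at time $s$. This contradicts $b^0\neq b^1$.
\end{proof}

\section{Couplings that are neither monotone nor potential}\label{sec:general}

Throughout this section, $y^*$ is as in Theorem \ref{thm:local}, $A:=A_{y^*}$ and $B:=B_{y^*}$. We first choose two directions of motion. We then construct a forced crossing for a model system with a linear coupling, and finally realize this system as a blow-up of the game near $y^*$.

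\subsection{Two directions}

\begin{Lem}\label{lem:directions}
There are $\tau_0>0$ and linearly independent $\xi,\eta\in E$ with the following property. Set $C:=A+\tau_0B$ and $\Lambda:=\|A\|+(\tau_0+1)\|B\|$. Then $\Lambda|\eta|^2<1/4$, and the function
$$
k(\theta):=-\xi\cdot C\xi+\frac{\theta\,(\xi\cdot C\eta)(\eta\cdot C\xi)}{1+\theta\,\eta\cdot C\eta},\qquad\theta\in[0,1],
$$
satisfies $k(1)<1<k(0)$.
\end{Lem}

\begin{proof}
The map $A+\tau B$ is symmetric for at most one $\tau$. It fails to be monotone for all small $\tau$ if $A$ is not monotone, and for all large $\tau$ if $B$ is not. So we can choose $\tau_0>0$ for which $C$ is neither symmetric nor monotone.

The open set $\{\xi:\xi\cdot C\xi<0\}$ is not contained in the proper subspace $\ker(C-C^\top)$. Hence there are $\xi,\eta$ with $\xi\cdot C\xi=-1$ and $\eta\cdot(C-C^\top)\xi\neq0$, and these vectors are linearly independent. Adding a multiple of $\xi$ to $\eta$ does not change the last quantity, and lets us arrange that $\eta\cdot(C+C^\top)\xi=0$. Then $\xi\cdot C\eta=-\eta\cdot C\xi\neq0$.

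Shrink $\eta$ until $\Lambda|\eta|^2<1/4$. Now $|\eta\cdot C\eta|<1/4$, so $k(1)<k(0)=1$. Since $k$ is quadratic in $\xi$, it remains to multiply $\xi$ by a number slightly larger than one.
\end{proof}

Set $\Psi(r):=\sqrt{1+r^2}$ and $\psi:=\Psi'$, so that $|\psi|\leq1$ and $\psi'(r)=(1+r^2)^{-3/2}$. For $\theta_1,\theta_2\in[0,1]$, define
$$
Y_{\theta_1,\theta_2}(y):=y+\theta_1\psi(\xi\cdot Cy)\,\xi+\theta_2(\eta\cdot Cy)\,\eta,\qquad y\in E.
$$

\begin{Lem}\label{lem:fold}
If $\theta_1k(\theta_2)>1$, then $(Y_{1,1},Y_{\theta_1,\theta_2})$ has a forced crossing in $E$.
\end{Lem}

\begin{proof}
Consider first arbitrary $\theta_1,\theta_2$. Apply $\xi\cdot C$ and $\eta\cdot C$ to the equation $Y_{\theta_1,\theta_2}(y)=v$, and eliminate $\eta\cdot Cy$. We find that $y\mapsto r=\xi\cdot Cy$ is a bijection from its solutions onto the roots of
$$
r-\theta_1k(\theta_2)\psi(r)=\xi\cdot Cv-\frac{\theta_2(\xi\cdot C\eta)(\eta\cdot Cv)}{1+\theta_2\,\eta\cdot C\eta}.
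$$
Since $DY_{\theta_1,\theta_2}$ is a perturbation of the identity of rank at most two, its determinant is that of a $2\times2$ matrix:
$$
\det DY_{\theta_1,\theta_2}(y)=(1+\theta_2\,\eta\cdot C\eta)\bigl(1-\theta_1k(\theta_2)\psi'(r)\bigr).
$$
As $k(1)<1$, the map $Y_{1,1}$ is a diffeomorphism of $E$. If $\bar k:=\theta_1k(\theta_2)>1$ and $v=0$, the scalar equation has the roots $r=\pm(\bar k^2-1)^{1/2}$. At both of them, $1-\bar k\psi'(r)=1-\bar k^{-2}>0$. The corresponding points form a forced crossing.
\end{proof}

\subsection{A model system}

For a convex function $\Phi:E\to\R$ and a vector $f\in E$, consider
\begin{equation}\label{eq:model}
m'=\nabla\Phi(p),\qquad p'=f+Bm,\qquad m_0=y\in E,\quad p_0=Ay.
\end{equation}

\begin{Prop}\label{prop:model}
There are a smooth convex $\Phi$ with bounded first and second derivatives, a vector $f\in E$ and times $0<\tau_1<\tau_2$ such that the maps $y\mapsto m_{\tau_2}(y)$ and $y\mapsto m_{\tau_1}(y)$, in this order, have a forced crossing in $E$.
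\end{Prop}

The population should be immobile until $\tau$ is close to $\tau_0$, then respond along $\xi$, and finally along $\eta$. But $\Phi$ may not depend on time. We therefore use a large drift $f$ to turn $\eta\cdot p$ into a clock.

\begin{proof}
\emph{Step 1: the data.} Choose $\kappa\in(0,1/2)$ with $(1-\kappa)k(\kappa)>1$. There are times $0<s_1<s_2=s_1+\kappa$ and a smooth convex function $S$ with
$$
S=0\ \text{on }(-\infty,0],\qquad S'(s_1)=\kappa,\qquad S(s_2)=1,\qquad S'=1\ \text{on }[s_2,\infty).
$$
Indeed, let $S'$ rise from $0$ to $\kappa$ on $[0,1]$, stay equal to $\kappa$ until $s_1$, and rise to $1$ on $[s_1,s_2]$. The length of the plateau is chosen to make $S(s_2)=1$. Then $S(s_1)\geq1-\kappa$. By Lemma \ref{lem:fold}, the pair
$$
P:=Y_{S(s_2),S'(s_2)}=Y_{1,1},\qquad R:=Y_{S(s_1),S'(s_1)}
$$
has a forced crossing.

For a large integer $n$, let $\tau_j:=\tau_0+s_j/n^2$, choose $f\in E$ with $\xi\cdot f=0$ and $\eta\cdot f=n^3$, and set
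$$
\Phi(p):=n^4\,S\Bigl(\frac{\eta\cdot p}{n}-n^2\tau_0+\frac{\Psi(\xi\cdot p)}{n^2}\Bigr).
$$
This function is convex, being a non-decreasing convex function of a convex function. Its first and second derivatives are bounded for each $n$. In the variables
$$
s:=n^2(\tau-\tau_0),\qquad q:=p-\tau f,\qquad\zeta:=\frac{\eta\cdot q}{n}+\frac{\Psi(\xi\cdot q)}{n^2},
$$
the system \eqref{eq:model} reads
\begin{equation}\label{eq:model-s}
\frac{\d m}{\d s}=S'(s+\zeta)\bigl(n\eta+\psi(\xi\cdot q)\xi\bigr),\qquad\frac{\d q}{\d\tau}=Bm,\qquad q|_{\tau=0}=Ay.
\end{equation}
Put $\tilde m:=m-nS(s)\eta$, and let $P_n(y)$ and $R_n(y)$ be the values of $\tilde m$ at $s_2$ and $s_1$. They differ from $m_{\tau_2}(y)$ and $m_{\tau_1}(y)$ by constants. It thus suffices to check the hypotheses of Lemma \ref{lem:stability}.

\emph{Step 2: convergence.} Let $y$ range over a bounded set and let $n$ be large. For $s\leq-1$, the solution is $m=y$ and $q=(A+\tau B)y$, because then $|\zeta|<1$ and $S'(s+\zeta)=0$. At $s=-1$, we therefore have $\tilde m=y$ and $q=Cy-n^{-2}By$. On $[-1,s_2]$,
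$$
\frac{\d\tilde m}{\d s}=n\bigl[S'(s+\zeta)-S'(s)\bigr]\eta+S'(s+\zeta)\psi(\xi\cdot q)\xi,\qquad\frac{\d q}{\d s}=\frac{B\tilde m}{n^2}+\frac{S(s)B\eta}{n}.
$$
As $n\to\infty$, the right-hand sides converge locally in $C^1$ to $S''(s)(\eta\cdot q)\eta+S'(s)\psi(\xi\cdot q)\xi$ and to $0$. The limiting system has the solution $q=Cy$, $\tilde m=Y_{S(s),S'(s)}(y)$. Hence $(P_n,R_n)\to(P,R)$ in $C^1_{\rm loc}(E)$.

\emph{Step 3: no distant preimages.} We claim that there is a constant $M$ such that, for large $n$,
\begin{equation}\label{eq:proper}
|y|\leq M(1+|P_n(y)|),\qquad y\in E.
\end{equation}
Set $c:=|\eta|+|\xi|/n$, and take $n$ so large that $\Lambda c^2\leq1/4$ and $\tau_2\leq\tau_0+1$. Fix any $y\in E$, and let $\bar\zeta:=n\max|\zeta|$, with the maximum taken over $0\leq\tau\leq\tau_2$. From $\Psi(r)\leq1+|r|$, we get
\begin{equation}\label{eq:est1}
\bar\zeta\leq1+c\max|q|.
\end{equation}
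Let $J:=\int_{-n^2\tau_0}^{s_2}S'(s+\zeta)\,\d s$. Since $S'$ is non-decreasing, $J$ lies between $S(s_2-\bar\zeta/n)$ and $S(s_2+\bar\zeta/n)$. As $0\leq S'\leq1$, this gives $|J-1|\leq\bar\zeta/n$. Integrating \eqref{eq:model-s},
\begin{equation}\label{eq:est2}
|P_n(y)-y|\leq n|J-1||\eta|+J|\xi|\leq|\xi|+c\bar\zeta,\qquad\max|m-y|\leq ncJ\leq c(n+\bar\zeta).
\end{equation}
Furthermore, $m=y$ as long as $s\leq-\bar\zeta/n$. So the set of $\tau\in[0,\tau_2]$ with $m_\tau\neq y$ has measure
$$
\vartheta\leq\min\bigl\{\tau_0+1,\ n^{-2}(s_2+\bar\zeta/n)\bigr\}.
$$
The equation for $q$ now yields
\begin{equation}\label{eq:est3}
\max|q|\leq\Lambda|y|+\|B\|\,\vartheta\,c(n+\bar\zeta)\leq\Lambda|y|+\Lambda c\bar\zeta+\|B\|c\Bigl(\frac{s_2}{n}+\frac{\bar\zeta}{n^2}\Bigr).
\end{equation}
Combining \eqref{eq:est1}--\eqref{eq:est3},
$$
\bar\zeta\leq1+\Lambda c\bigl(|P_n(y)|+|\xi|\bigr)+\frac{\|B\|c^2s_2}{n}+\Bigl(2\Lambda c^2+\frac{\|B\|c^2}{n^2}\Bigr)\bar\zeta.
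$$
The last coefficient is at most $3/4$ for large $n$. Hence $\bar\zeta$ is bounded by a constant times $1+|P_n(y)|$, and \eqref{eq:proper} follows from \eqref{eq:est2}.

By Steps 2 and 3, Lemma \ref{lem:stability} applies with $K$ a large ball. Any sufficiently large $n$ has the required property.
\end{proof}

\begin{Rmk}
The model system is itself a mean-field game with Brownian noise. Let a player control $\d\mathsf Y=a\,\d t+\d\mathsf W$ in $E$, and pay $\Phi^*(-a)+\mathsf Y\cdot(f+Bm)$ per unit of time and $\mathsf Y\cdot Am$ at the end. Here $m$ is the current mean of the population and $\Phi^*$ is the convex conjugate. The value is affine in $\mathsf Y$ with gradient $p$, and the optimal drift is $-\nabla\Phi(p)$. Two equilibria that start from Gaussian laws with the same covariance meet as soon as their means do. So Proposition \ref{prop:model} also gives diffusive games in which no value function on the space of measures is consistent with the equilibria.
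\end{Rmk}

\subsection{The switching cost}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\Phi,f,\tau_1,\tau_2$ be as in Proposition \ref{prop:model}, and let $h=\sigma=0$.

\emph{Step 1: the cost.} Fix $\lambda>0$ with $\lambda y^*_z\geq2+\sup|\nabla\Phi|$ for all $z\in\cX$. For $\eps\in(0,1]$ and $u\in\R^d$, write $w:=\Pi(u-g(y^*))$ and define
$$
\tilde H_x(u):=\eps f_x-F_x(y^*)+\eps\lambda\,(y^*-e_x)\cdot w-\eps^2\Phi(w/\eps)-\frac{\eps^2}{2}|w|^2.
$$
This is a smooth function of $\Delta_xu\in\R^{d-1}$, whose Hessian lies between two negative multiples of the identity. Hence
$$
\ell(x,a):=\max_{u\in\R^d}\,\{\tilde H_x(u)-a\cdot\Delta_xu\}
$$
is smooth on $\R^{d-1}$, with Hessian between two positive multiples of the identity. By duality, $\tilde H_x(u)$ is the minimum of $\ell(x,a)+a\cdot\Delta_xu$ over all $a\in\R^{d-1}$. It is attained at the off-diagonal part of
\begin{equation}\label{eq:rates}
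\nabla\tilde H_x(u)=\eps\bigl[\lambda(y^*-e_x)-\nabla\Phi(w/\eps)-\eps w\bigr].
\end{equation}
On the open set $G:=\{u:\eps|w|<1\}$, these off-diagonal entries are at least $\eps$. So $H=\tilde H$ on $G$, and the rows of $Q$ are given by \eqref{eq:rates}. The same is true for every noise level $\sigma^2\leq\eps$, which gives condition (a) of Proposition \ref{prop:obstruction}. Condition (b) holds because $w\mapsto\nabla\Phi(w/\eps)+\eps w$ is strictly monotone.

\emph{Step 2: the characteristics.} As long as $U\in G$, the equations \eqref{eq:char} become
\begin{equation}\label{eq:char-eps}
X'=\eps\lambda(X-y^*)+\eps\nabla\Phi(w/\eps)+\eps^2w,\qquad w'=\eps f+\Pi\bigl(F(X)-F(y^*)\bigr)-\eps\lambda w.
\end{equation}
Since $F$ and $g$ are bounded, the second equation bounds $|w|$ on $[0,\tau_2]$, uniformly in $\eps$ and $y\in\Sigma$. For small $\eps$, no characteristic can therefore leave $G$. The first equation then gives
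\begin{equation}\label{eq:slow}
|X_{\tau_2}(y)-y|\leq M\eps,\qquad y\in\Sigma,
\end{equation}
with $M$ independent of $\eps$.

\emph{Step 3: the blow-up.} Write $y=y^*+\eps v$, $X=y^*+\eps m$ and $w=\eps p$. Then \eqref{eq:char-eps} becomes
$$
m'=\nabla\Phi(p)+\eps\lambda m+\eps^2p,\qquad p'=f+\frac1\eps\Pi\bigl(F(y^*+\eps m)-F(y^*)\bigr)-\eps\lambda p,
$$
with $m_0=v$ and $p_0=\eps^{-1}\Pi(g(y^*+\eps v)-g(y^*))$. As $\eps\to0$, the right-hand sides and the initial data converge locally in $C^1$ to those of \eqref{eq:model}. Hence so do the maps $v\mapsto m_{\tau_j}$, which are defined on $\eps^{-1}(\Sigma-y^*)$. By \eqref{eq:slow}, $|m_{\tau_2}-v|\leq M$ on this entire domain.

Lemma \ref{lem:stability} now shows that, for small $\eps$, the pair $(X_{\tau_2},X_{\tau_1})$ has a forced crossing $(y^0,y^1)$ with $X_{\tau_2}(y^i)=y^*+O(\eps)\in\Sigma^\circ$. We conclude by Proposition \ref{prop:obstruction}.
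\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy} (ii)]
Since the coupling is not monotone, the open set of $y\in\Sigma^\circ$ at which $A_y$ and $B_y$ are not both monotone is non-empty. Since the coupling is not potential, Poincar\'e's lemma shows that the analytic map $y\mapsto(A_y-A_y^\top,B_y-B_y^\top)$ does not vanish identically on $\Sigma^\circ$. It is therefore non-zero on a dense set. These two sets have a common point, at which Theorem \ref{thm:local} applies.
\end{proof}

\section{Rock-paper-scissors}\label{sec:RPS}

This section proves Theorem \ref{thm:RPS}. Here the equilibria become forced for a different reason: on a long horizon, they must all end near the unique equilibrium of the static game. We take $h=\sigma=0$, so that
$$
\hat a_z(x,u)=(u_x-u_z)^+,\qquad H_x(u)=-\frac12\sum_{z\neq x}\bigl((u_x-u_z)^+\bigr)^2.
$$
Set $y^*:=(\rho,\rho,1)/(2\rho+1)$. Then $Ay^*=0$, and $A$ takes its values in $E$. In the basis $b_1:=e_1-e_3$, $b_2:=e_2-e_3$ of $E$,
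\begin{equation}\label{eq:gram}
\Gamma:=(b_i\cdot Ab_j)_{i,j}=\begin{pmatrix}\rho-1&\rho+2\\-\rho-2&1-\rho\end{pmatrix},\qquad\det\Gamma=3(2\rho+1).
\end{equation}
In particular, $A$ is invertible on $E$. The hyperplanes $\{u_x=u_z\}$ are invariant under $U'=H(U)$. Thus the entries of $U$ keep their order along a characteristic, and distinct entries stay distinct.

\begin{Lem}\label{lem:static}
There is a constant $M$ such that $|y-y^*|\leq M/\tau$ whenever $y\in\Sigma$ and $X_\tau(y)\in\Sigma$.
\end{Lem}

\begin{proof}
Let $\mathrm{gap}(y):=y\cdot Ay-\min_x(Ay)_x$. The smallest entry of $U_\tau(y)$ is constant in $\tau$. The excess $D$ of any other entry over it satisfies $D'\leq-D^2/2$, so $D\leq2/\tau$. By Lemma \ref{lem:verification} and $\ell\geq0$, we have $y\cdot Ay\leq X_\tau(y)\cdot U_\tau(y)$. Therefore $\mathrm{gap}(y)\leq2/\tau$.

It remains to bound $\mathrm{gap}(y)$ below by a positive multiple of $|y-y^*|$. Near $y^*$, this follows from the invertibility of $A$ on $E$ and
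$$
\mathrm{gap}(y)\geq\min_xy_x\cdot\Bigl(\max_x(Ay)_x-\min_x(Ay)_x\Bigr).
$$
Away from $y^*$, it follows by compactness once we know that $y^*$ is the only zero. Suppose that $\mathrm{gap}(y)=0$, and let $\tilde y:=(y_1,y_2,\rho y_3)$. The vector
$$
Ay=(\tilde y_2-\tilde y_3,\ \tilde y_3-\tilde y_1,\ \tilde y_1-\tilde y_2)
$$
is orthogonal to $\tilde y$ and attains its minimum on the whole support of $\tilde y$. So this minimum is zero. As the entries of $Ay$ sum to zero, we get $Ay=0$ and $y=y^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RPS}]
\emph{Step 1: scaling.} Let $\mathsf X_\tau(y,w)$ be the first component of the solution of \eqref{eq:char} with initial value $(y,w)$. By homogeneity of $H$ and $Q$, we have $\mathsf X_\tau(y,rw)=\mathsf X_{r\tau}(y,w)$ for $r>0$. Its initial velocity at $y^*$ is
$$
L(w):=-y^*Q(w)=\sum_{x,z}y^*_x\,(w_x-w_z)^+(e_x-e_z).
$$
Fix $\tau_1>0$, to be chosen below. For $v\in n(\Sigma-y^*)$, define
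\begin{align*}
P_n(v)&:=X_n(y^*+v/n)=\mathsf X_1(y^*+v/n,Av),\\
R_n(v)&:=n\bigl(X_{\tau_1}(y^*+v/n)-y^*\bigr)=n\bigl(\mathsf X_{\tau_1/n}(y^*+v/n,Av)-y^*\bigr).
\end{align*}
As $n\to\infty$, these maps converge locally uniformly on $E$ to
$$
P(v):=\mathsf X_1(y^*,Av),\qquad R(v):=v+\tau_1L(Av).
$$
The convergence holds in $C^1$ near every $v$ for which $Av$ has distinct entries, because \eqref{eq:char} is smooth near the corresponding trajectories. By Lemma \ref{lem:static}, the sets $P_n^{-1}(\Sigma)$ are uniformly bounded.

\emph{Step 2: $R$ folds.} On each cone where the entries of $w$ have a fixed strict order, $L$ is the linear map $\sum_{x<z}c_{xz}(e_x-e_z)(e_x-e_z)^\top$. Here $c_{xz}$ is $y^*_x$ if $w_x>w_z$, and $y^*_z$ otherwise. In the basis $b_1,b_2$, the matrix of $LA$ is
$$
\begin{pmatrix}c_{12}+c_{13}&-c_{12}\\-c_{12}&c_{12}+c_{23}\end{pmatrix}\Gamma.
$$
By \eqref{eq:gram}, $LA$ is invertible and
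$$
\det DR=1+\tau_1(\rho-1)(c_{13}-c_{23})+3\tau_1^2(2\rho+1)(c_{12}c_{13}+c_{12}c_{23}+c_{13}c_{23}).
$$
Let $K_0$ and $K_1$ be the open sectors of $E$ on which $w=Av$ satisfies $w_2>w_1>w_3$ and $w_2>w_3>w_1$, respectively. They share a boundary ray. On $K_0$, all three weights equal $\rho/(2\rho+1)$, so $\det DR>0$. On $K_1$, only $c_{13}$ changes, to $1/(2\rho+1)$, and
$$
\det DR=1-\frac{(\rho-1)^2}{2\rho+1}\,\tau_1+\frac{3\rho(\rho+2)}{2\rho+1}\,\tau_1^2.
$$
This is negative for some $\tau_1>0$ exactly when $(\rho-1)^4>12\rho(\rho+2)(2\rho+1)$. For $\rho=30$, the inequality reads $707281>702720$. The ratio of its two sides increases with $\rho$, so it holds for all $\rho\geq30$. We fix such a $\tau_1$.

The map $R$ is continuous, and it is linear on $K_0$ and on $K_1$ with determinants of opposite signs. Hence the sectors $R(K_0)$ and $R(K_1)$ lie on the same side of their common boundary ray, and they overlap. Choose $v^i\in K_i$ with $R(v^0)=R(v^1)$. This equality persists if both points are multiplied by $r>0$.

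\emph{Step 3: the crossing is forced.} In $C^1$ near $v^i$, we have
$$
P(rv)=\mathsf X_r(y^*,Av)=y^*+rL(Av)+O(r^2)\qquad\text{as }r\downarrow0.
$$
After replacing $v^i$ by $rv^i$ with $r$ small, we may thus assume that $P(v^i)\in\Sigma^\circ$ and that $DP(v^i)$ is invertible.

Suppose that $P(v)=P(v^i)$ for some $v\in E$. Read forward in time, the two trajectories are controlled flows in $\Sigma^\circ$ on a time interval of length one. Both start at $P(v^i)$ and end at $y^*$, and they are optimal for the terminal costs $Av$ and $Av^i$, respectively. Apply Lemma \ref{lem:verification} to both flows with each of these terminal costs, and add. The terminal terms cancel because the flows have the same endpoint, and we find that the two controls coincide. At the terminal time, this says that $Q(Av)=Q(Av^i)$. Since
\begin{equation}\label{eq:injective}
Q(u)_{xz}-Q(u)_{zx}=u_x-u_z,
\end{equation}
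it follows that $Av=Av^i$, and so $v=v^i$. Hence $(v^0,v^1)$ is a forced crossing of $(P,R)$.

\emph{Step 4: conclusion.} By Step 1 and Lemma \ref{lem:stability} with $\cN=\Sigma^\circ$, the pair $(X_n,X_{\tau_1})$ has a forced crossing $(y^0,y^1)$ for some large $n$. Moreover, $X_n(y^i)\in\Sigma^\circ$ and $Ay^i$ has distinct entries. For some $c>0$, the curves $U_\tau(y^i)$, $0\leq\tau\leq n$, therefore lie in
$$
G:=\{u\in\R^3:|u_x-u_z|>c\text{ for all }x\neq z\}.
$$
The off-diagonal entries of $Q^\sigma$ are $\max\{\sigma^2,u_x-u_z\}$. For $\sigma^2<c$, they are affine on each component of $G$ and differ from those of $Q$ by a constant of size at most $\sigma^2$. This gives condition (a) of Proposition \ref{prop:obstruction}, and \eqref{eq:injective} gives condition (b). That proposition completes the proof of Theorem \ref{thm:RPS}, and also of Corollary \ref{cor:N}.
\end{proof}

\end{document}
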